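# The largest two-distance set in almost every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all but $O(D^{9/10})$ of the dimensions $d\le D$, the largest two-distance set in $\mathbb R^d$ has exactly $\binom{d+1}2$ points and is unique up to similarity: it consists of the edge midpoints of a regular simplex. The points are not assumed to lie on a sphere. As a consequence, Erdős's problem on isosceles sets is also solved in almost every dimension.

## 1. Introduction

The basic problem on few-distance sets is to find the largest subsets of $\mathbb R^d$ with $s$ distances, and to classify them. For example, Shinohara [Sh] proved that the icosahedron is the unique largest three-distance set in $\mathbb R^3$. Further small cases are in [SÖ]. To our knowledge, there is no $s\ge2$ for which the maximum was known in infinitely many dimensions.

Let $g(d)$ be the maximum for $s=2$. The set
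$$J_d=\{e_i+e_l:1\le i<l\le d+1\}$$
is similar to the set of edge midpoints of a regular $d$-simplex. Together with the upper bound of Blokhuis [Bl] and Bannai–Bannai–Stanton [BBS], it gives
$$\binom{d+1}2\le g(d)\le\binom{d+2}2 .$$
These have remained the best general bounds. The following is also known.

- The value $g(d)$ is known for $d\le8$ (see Lisoněk [Li]) and, by recent work of Bu, Lee, Sheng, Tsai, Yi and Yu [B+], for $d\le22$. The latter paper also settles the distance ratio $1:\sqrt2$ for every $d\ge9$.
- $J_d$ is not always optimal: $g(8)=45$, $g(22)=275$, and $g(23)\ge277$ [GKM].
- For sets lying *on a sphere*, Glazyrin and Yu [GY], building on Musin [Mu], proved that the maximum is $\binom{d+1}2$ if $d\ge7$ and $d+3$ is not an odd square.

We solve the unrestricted problem in a set of dimensions of density one.

**Theorem 1.** For all but $O(D^{9/10})$ integers $d\le D$ we have $g(d)=\binom{d+1}2$, and every two-distance set of this size in $\mathbb R^d$ is similar to $J_d$.

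The possible exceptions can be located. Larman, Rogers and Seidel [LRS] proved that if a two-distance set in $\mathbb R^d$ has more than $2d+3$ points, then its squared distances have ratio $(k-1):k$ for an integer $k\ge2$. We write $a=2k-1$.

**Theorem 2.** There is an absolute constant $C$ with the following property. Let $d\ge C$, and let $X\subset\mathbb R^d$ be a two-distance set with $|X|\ge\binom{d+1}2$ that is not similar to $J_d$. Then either

1. $-3\le d-a^2\le Ca^{4/5}$, or
2. for some integer $q$ with $2\le q\le Ca^{3/5}$,
$$\Big|\,d-\frac{(aq-2)^2}{q^2-1}\Big|\le C\Big(1+\frac{q^2}a\Big).$$

We also obtain a bound valid in every dimension. It improves $\binom{d+2}2$ unless $d$ is within a bounded distance of an odd square.

**Theorem 3.** Let $\Delta(d)$ be the least positive integer such that $d+4-\Delta(d)$ is an odd square. Then $g(d)\le\binom{d+1}2+O(d/\Delta(d))$.

In 1946 Erdős asked for the largest size $\operatorname{iso}(d)$ of a subset of $\mathbb R^d$ all of whose triangles are isosceles. Yi [Yi, Corollary 1.5] proved that $\operatorname{iso}(d)=\max\{g(d),\binom{d+1}2+1\}$ if $d\ge8$ and neither $d+2$ nor $d+3$ is an odd square. Theorem 1 therefore gives:

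**Corollary 4.** $\operatorname{iso}(d)=\binom{d+1}2+1$ for all but $O(D^{9/10})$ integers $d\le D$.

We do not compute the constants, and we do not determine $g(d)$ in the exceptional dimensions.

**Method.** Bounded $k$ is treated combinatorially in Section 2. For large $k$, we first show that $X$ is nearly isotropic and nearly spherical. Its third moments then define a nearly associative algebra, in which most points of $X$ are nearly idempotent. This represents the points by nearly commuting projections. The trace of a product of two such projections is nearly an integer, which gives a Diophantine condition on $(a,d)$.

Inequality (6) below is a quantitative form of the argument of [Bl, BBS]. Our use of it is in the spirit of Balla's matrix projection method [Ba]. The passage from symmetric fourth moments to commuting matrices was suggested by É. Cartan's theory of exteriorly orthogonal quadratic forms. Section 2 uses the projection idea of [BDKS] and the root system method of [CGSS].

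Throughout, $X\subset\mathbb R^d$ is a two-distance set with $N=|X|\ge\binom{d+1}2$, and $d$ is large.

## 2. Bounded ratios

**Proposition 5.** Fix $k$. If $d$ is large in terms of $k$, then $k=2$ and $X$ is similar to $J_d$.

We use a theorem of Jiang, Tidor, Yao, Zhang and Zhao [J+, Theorem 1.13], in the following special case. Fix $-1\le t_-<0\le t_+<1$ with $(1-t_+)/(t_+-t_-)=k-1$, and put $p=\lfloor -t_+/t_-\rfloor+1$. Then a set of unit vectors in $\mathbb R^d$ with inner products $t_\pm$ has size at most $\max(1,p/2)\frac{k}{k-1}d+O(1)$.

After rescaling, this gives the following statement.

(∗) Fix $\xi>0$. A set of vectors in $\mathbb R^d$ with squared norm $k-\xi$ and inner products in $\{1-\xi,-\xi\}$ has size $O(d)$. If $\frac1{k+1}<\xi\le\frac1k$, its size is at most $\frac{k^2}{2(k-1)}d+O(1)$.

(For $\xi>1$ all inner products are negative, so the size is at most $d+1$.)

*Proof of Proposition 5.* Scale the squared distances to $2k-2$ and $2k$, and join two points if they are at the shorter distance. The matrix $B_{xy}=k-|x-y|^2/2$ is the adjacency matrix plus $k$ times the identity. It has rank at most $d+2$.

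Let $Z\subset X$, and let $o$ be an affine combination of $Z$ with weights $w$. If $x,y\notin Z$, possibly equal, have the same neighbourhood $S$ in $Z$, then
$$\langle x-o,y-o\rangle=B_{xy}-\xi,\qquad \xi=2w(S)-w^TBw.\tag{1}$$

For a $k$-clique with uniform weights and $S=Z$, we get $\xi=1/k$. So a $k$-clique has $O(d)$ common neighbours. Hence every $Y\subset X$ with $|Y|/d$ large contains a vertex with at least $|Y|/(2k)-1$ non-neighbours in $Y$. Otherwise we could greedily find a $k$-clique with $|Y|/2$ common neighbours. Iterating, we find an independent set $Z$ of size $t$, where $t$ is a large constant.

Give one point $i\in Z$ weight $1/k$, and give the others equal weights. If $i\in S$, then
$$\xi\ge\frac1k-\frac{(k-1)^2}{k(t-1)},$$
with equality when $S=\{i\}$. By (∗), the set $X'$ of points outside $Z$ with no neighbour in $Z$ has size $n=N-O(d)$.

For $x\in X'$, apply the same weighting to $Z\cup\{x\}$ with $S=\{x\}$. It shows that $x$ has at most $\frac{k^2}{2(k-1)}d+O(1)$ neighbours in $X'$. The inequality $(\operatorname{tr}B)^2\le\operatorname{rank}B\cdot\operatorname{tr}B^2$, applied on $X'$, gives $n\le\frac{d^2}{2(k-1)}+O(d)$. Thus $k=2$.

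The case $k=2$ is [B+, Theorem 1.1]. We include a short proof for large $d$.

Suppose $x\notin Z$ has $s$ neighbours in $Z$, with $0<s<t$. Spread weight $3/2$ evenly over them and weight $-1/2$ evenly over the rest of $Z$. Then (1) gives $0\le-1+\frac9{2s}+\frac1{2(t-s)}$, so $s\le9$. A point adjacent to all of $Z$ is at distance $\sqrt{2/t}$ from the centroid of $Z$. So there is at most one such point $y$. Let $X''$ be $X$ with this point removed, if it exists.

For any ten points of $X''$, at least $t-100$ other points of $Z$ are non-adjacent to all ten. By (1), the corresponding block of $B$ becomes positive semidefinite when $2/(t-100)$ is added to every entry. There are finitely many possible blocks, so for large $t$ the block itself is positive semidefinite. A minimal graph with least eigenvalue below $-2$ has at most ten vertices [KRS]. Therefore $B\succeq0$ on $X''$.

Thus $X''$ is congruent to a set of roots with inner products $0$ and $1$, in a simply laced root system of rank at most $d+1$. In a component $D_n$, a coordinate that occurs with both signs occurs in exactly two of these roots. If $n'$ coordinates do not occur with both signs, the component contains at most $\binom{n'}2+2(n-n')$ points. Similarly, $A_n\subset D_{n+1}$ contains at most $(n+1)^2/4+2(n+1)$ points. A component of type $E$ contains at most 120.

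Since $|X''|\ge\binom{d+1}2-1$, convexity forces a single component $D_{d+1}$ with $n'=d+1$. So we may assume $X''\subset J_d$, with at most one point missing.

If $y$ exists, it lies in the affine hull $\sum y_i=2$ of $X''$, and $|y|\le2\sqrt{2/t}$. It is therefore at the shorter distance from all of $X''$. So $y_i+y_l=|y|^2/2$ for all pairs but at most one. This forces $y_i=2/(d+1)$ for all $i$, and that vector fails the equation. Hence $X=J_d$. ∎

## 3. Moment identities

From now on $a\ge a_0$, where $a_0$ is a large absolute constant. Put
$$j=d-a^2,\qquad \beta=(a^2-1)/N.$$

**Conventions.** Constants in $O$, $\lesssim$ and $\asymp$ are absolute. They do not depend on $a_0$, or on the constant $j_0$ introduced below. The norm $\|\cdot\|$ of a matrix, tensor or operator is the Hilbert–Schmidt norm, and error terms $O(\cdot)$ refer to this norm. We write $\|\cdot\|_{\rm op}$ for the operator norm.

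$\mathbb E$ is the average over $X$, and $\|f\|_2^2=\mathbb Ef^2$. The space of functions on $X$ with mean zero is $L_0^2$. The space of symmetric $d\times d$ matrices is $\mathrm{Sym}$. We write $Q(x)=x^TQx$ and $v\odot w=(vw^T+wv^T)/2$.

Scale the squared distances to $2(a\pm1)$, and translate so that $\mathbb Ex=0$. Define
$$\Sigma=\mathbb E\,xx^T,\quad \rho=\operatorname{tr}\Sigma,\quad \sigma=\rho/d,\quad c=\rho-a,$$
$$E=\Sigma-\sigma I,\quad \eta=\|E\|/\sigma,\qquad z(x)=(|x|^2-\rho)/2,\quad \zeta=\|z\|_2 .$$
For a function $f$, put $m_f=\mathbb Ef(x)x$ and $S_f=\mathbb Ef(x)xx^T$. Write $m=m_z$. Note that $|m_f|^2\le\|\Sigma\|_{\rm op}\|f\|_2^2$.

The kernel
$$M_{xy}=a-\tfrac12|x-y|^2=\langle x,y\rangle-c-z(x)-z(y)$$
equals $a$ on the diagonal and $\pm1$ off it. With $b=c+z(x)+z(y)$, this gives
$$\langle x,y\rangle^2=1+(a^2-1)1_{x=y}+2b\langle x,y\rangle-b^2 .$$

Averaging this against $f(x)f(y)$, for $f\in L_0^2$, gives
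$$\|S_f\|^2=\beta\|f\|_2^2+2c|m_f|^2+4\langle m_{zf},m_f\rangle-2(\mathbb Ezf)^2.\tag{2}$$
Averaging it over $y$, and then also over $x$, gives
$$(c+z)^2=c^2+\zeta^2+r,\qquad r(x):=2\langle m,x\rangle-2\sigma z(x)-\big(E(x)-\mathbb E\,E(x)\big),\tag{3}$$
$$1+\beta=\|\Sigma\|^2+c^2+2\zeta^2.\tag{4}$$
Since $\|\Sigma\|^2=\rho^2/d+\sigma^2\eta^2$, we can rewrite (4) as
$$j/d=c^2+2c\sigma+2\zeta^2+\sigma^2\eta^2-\beta-c^2/d.\tag{5}$$

By (4), $1+\beta\ge\rho^2/d+c^2\ge a^2/(d+1)$. This is the known relative bound (see [B+]). Since $N\ge\binom{d+1}2$, it gives $a^2\le d+3+4/(d-2)$. Hence $j\ge-3$.

Since $c+z(x)=-\mathbb E_yM_{xy}$, we have $|c+z|\le2$, $|c|\le2$ and $|z|\le4$. Thus $|x|^2=a+O(1)$, and $|\langle x,y\rangle|\le7$ for $x\ne y$. Using also $N\le\binom{d+2}2$, we have
$$\sigma\asymp a/d,\qquad \beta\asymp\sigma^2,\qquad \|\Sigma\|\lesssim1 .$$

Define $\mathcal S:L_0^2\to\mathrm{Sym}$ by $f\mapsto S_f$. Put $\mathcal C=\mathcal S\mathcal S^*$ and $V=\|\mathcal S\|_{\rm op}^2$. Then $\mathcal S^*Q$ is the function $Q(x)-\mathbb EQ(x)$, so
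$$\operatorname{Var}Q(x)=\langle\mathcal CQ,Q\rangle\le V\|Q\|^2.$$

Let $Q^\perp$ be the component of the function $Q(x)$ orthogonal to all affine functions on $X$. By (2), $\mathcal S/\sqrt\beta$ is a contraction on the functions orthogonal to affine functions. It is an isometry on those that are also orthogonal to $z$, and these form a space of dimension at least $N-d-2$. Let $\Pi$ be the projection of $\mathrm{Sym}$ onto the orthogonal complement of the image of that space. By duality,
$$\beta\|(1-\Pi)Q\|^2\le\|Q^\perp\|_2^2\le\beta\|Q\|^2,\qquad \operatorname{rank}\Pi\le d+2.\tag{6}$$

For a self-adjoint operator $\mathcal A$ on $\mathrm{Sym}$, define the $d\times d$ matrix $\operatorname{Ric}\mathcal A$ by
$$v^T(\operatorname{Ric}\mathcal A)w=\sum_i\langle\mathcal A(v\odot e_i),w\odot e_i\rangle .$$
This contraction preserves positivity and trace, and
$$\|\operatorname{Ric}\mathcal A\|\le\sqrt d\,\|\mathcal A\|,\qquad \operatorname{Ric}1=\tfrac{d+1}2I,\qquad \operatorname{Ric}\mathcal C=\rho\Sigma+2S_z-\Sigma^2.\tag{7}$$

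## 4. The covariance has no large eigenvalue

**Proposition 6.** $\|\Sigma\|_{\rm op}\lesssim\sigma$.

*Proof.* Let $s=\|\Sigma\|_{\rm op}$. Then $\sigma\le s\lesssim1$, and $V\lesssim s$ by (2). Let $v$ be a unit eigenvector for $s$, and put $\phi(x)=\langle v,x\rangle$. Project each coordinate of $\phi(x)x$ onto the affine functions. By (6),
$$\phi(x)x=Gx+w+\psi(x),\qquad \mathbb E|\psi|^2\le\beta d,$$
for some matrix $G$ and vector $w$. We first show that $G$ is close to a scalar matrix plus a matrix of bounded rank.

*Step 1.* Let $\mathbb R^d=Y\oplus Z$ be an orthogonal decomposition whose dimensions differ by at most one, with projections $P_Y,P_Z$. We claim that $P_ZG^TP_Y$ is within $O(\sqrt a)$ of a matrix of rank at most 3.

Put $Q_{p,p'}=(G^Tp)\odot p'-p\odot(G^Tp')$. Since $\langle p,\phi x\rangle\langle p',x\rangle=\langle p,x\rangle\langle p',\phi x\rangle$, the function $Q_{p,p'}(x)$ differs by a linear function from
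$$\langle p,x\rangle\langle p',\psi\rangle-\langle p,\psi\rangle\langle p',x\rangle.$$
Let $p$ and $p'$ each run over an orthonormal system. Then (6) gives
$$\sum_{p,p'}\|(1-\Pi)Q_{p,p'}\|^2\le4\beta^{-1}\mathbb E|x|^2|\psi|^2\lesssim ad .$$

Let $n=\dim Z$, and let $\tau_1\ge\dots\ge\tau_n$ be the $n$ largest singular values of $P_ZG^TP_Y$. Choose orthonormal vectors $p_1,\dots,p_{n-1}\in Y$ and an orthonormal basis $p'_1,\dots,p'_n$ of $Z$ with $P_ZG^Tp_i=\tau_ip_i'$. For $i<l$, the matrices
$$P_ZQ_{p_i,p'_l}P_Z=\tau_i\,p_i'\odot p_l'$$
are pairwise orthogonal and have squared norms $\tau_i^2/2$. The sum of their squared distances from the space $P_Z(\operatorname{im}\Pi)P_Z$ is $O(ad)$.

That space has dimension at most $d+2\le3n-6$, and $3n-6$ is the number of pairs with $i\le3$. The Eckart–Young theorem gives $\sum_{i\ge4}(n-i)\tau_i^2\lesssim ad$. Since the $\tau_i$ decrease, $\sum_{i\ge4}\tau_i^2\lesssim a$. This proves the claim.

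*Step 2.* Let $\Omega=P_Y-P_Z$. Apply Step 1 to $(Y,Z)$ and to $(Z,Y)$. It shows that the symmetric and skew parts of $G-\Omega G\Omega$ are each within $O(\sqrt a)$ of a matrix of rank at most 12.

By the normal form of a skew matrix, we can choose $\Omega$ to anticommute with the skew part of $G$. Alternatively, we can choose $\Omega$ to reverse an eigenbasis of the symmetric part, ordered by the eigenvalues $h_1\ge\dots\ge h_d$. For a median $t$ of these eigenvalues, $|h_i-t|\le|h_i-h_{d+1-i}|$. The two choices together give
$$G=tI+F+G',\qquad \operatorname{rank}F\le24,\qquad \|G'\|^2\lesssim a.$$

*Step 3.* Let $P$ be the projection onto $(\operatorname{im}F+\mathbb Rw)^\perp$, which has codimension at most 25. Then
$$(\phi-t)|Px|^2=\langle PG'x,x\rangle+\langle P\psi,x\rangle .$$
Let $t_1=\mathbb E\langle PG'x,x\rangle/\rho$. Since $\|\Sigma\|^2\le\rho s$, we have $t_1^2\lesssim s$. The function $\rho-|Px|^2=|(I-P)x|^2-2z$ has $L^2$ norm $O(1)$. Therefore, with $t'=t+t_1$,
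$$\mathbb E(\phi-t')^2|Px|^4\lesssim V\|G'\|^2+a\beta d+t_1^2\lesssim as+a^2\sigma .$$

Only $O(1)$ points satisfy $|Px|^2<a/2$. Indeed, each such point has inner product at least $\sqrt{a/75}$ with one of at most 50 fixed unit vectors. If $n$ points share one of these vectors, the squared norm of their sum gives $n^2a/75\le2an+7n^2$. So $n=O(1)$.

The other points contribute $O(s/a+\sigma)$ to $\mathbb E(\phi-t')^2$. Since $|\phi|\lesssim\sqrt a$, this implies $|t'|\lesssim\sqrt a$. So the exceptional points contribute $O(a/N)$. Thus $s\le\mathbb E(\phi-t')^2\lesssim s/a+\sigma$, and the result follows because $a\ge a_0$. ∎

## 5. The set is nearly spherical

In Sections 5–7 we also assume $j\ge j_0$, where $j_0$ is a large absolute constant.

**Proposition 7.** We have $c>0$ and $c\asymp\sqrt{j/d}$. Put $\epsilon=\sigma/c$, so that $\epsilon\asymp a/\sqrt{dj}\le j^{-1/2}$. Then
$$\eta^2\lesssim1/\epsilon,\qquad V\lesssim c\sigma,\qquad \|S_z\|+\sqrt c\,|m|+\zeta^2\lesssim\sigma^2(1+\eta).\tag{8}$$

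*Proof.* Put $\omega=\sigma+|c|+\zeta$. By (6), the matrix $H=\operatorname{Ric}(\mathcal C-\beta+\beta\Pi)$ is positive semidefinite. We have $\operatorname{tr}S_z=2\zeta^2$ and $\beta\binom{d+1}2=a^2-1+O(\beta d)$. So (4) and (7) give
$$\operatorname{tr}H=2c\rho+6\zeta^2+O(\rho\sigma).$$
In particular,
$$c\ge-O(\sigma)-3\zeta^2/\rho.\tag{9}$$

Each term on the right of
$$\rho\Sigma-\tfrac{\beta(d+1)}2I=H-2S_z+\Sigma^2-\beta\operatorname{Ric}\Pi$$
has trace norm $O(\rho\omega)$. So $E$ has trace norm $O(\omega)$. By Proposition 6, $\|E\|^2\lesssim\sigma\omega$. Now (5) reads
$$j/d=c^2+2\zeta^2+O(\sigma\omega).\tag{10}$$
Hence $\sigma/\omega\lesssim j^{-1/2}$, which is small.

The function $r$ in (3) has mean zero, and
$$\|r\|_2\lesssim\sigma\zeta+\sqrt V\,\sigma\eta\lesssim\sigma\omega+\sqrt{V\sigma\omega}.\tag{11}$$
Let $f\in L_0^2$ be a unit vector. By Cauchy–Schwarz and (3),
$$|m_{(c+z)f}|^2\le\|S_{(c+z)^2}\|_{\rm op}\lesssim\sigma\omega^2+\sqrt V\|r\|_2 .$$
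The two middle terms of (2) sum to $4\langle m_{(c+z)f},m_f\rangle-2c|m_f|^2$. Therefore
$$V^2\lesssim(\sigma\omega)^2+\sigma\sqrt V\|r\|_2\lesssim(\sigma\omega)^2+(\sigma\omega)^{3/2}V^{1/2}+\sigma\omega V .$$
It follows that $V\lesssim\sigma\omega$ and $\|r\|_2\lesssim\sigma\omega$.

By (3), $m_{z^2}=m_r-2cm$. Taking $f=z$ in (2) therefore gives
$$\|S_z\|^2+6c|m|^2+2\zeta^4=\beta\zeta^2+4\langle m_r,m\rangle.\tag{12}$$
Here $|m|\lesssim\sqrt\sigma\,\zeta$ and $|m_r|\lesssim\sqrt\sigma\|r\|_2$. Using (9), we get $\zeta^4\lesssim\sigma^2\omega\zeta+\zeta^4/d$. Thus $\zeta/\omega\lesssim(\sigma/\omega)^{2/3}$, which is also small.

Consequently $|c|\ge\omega/2$. By (9), $c>0$, and by (10), $c^2\asymp j/d$. The first two bounds in (8) follow.

Finally, (11) gives
$$4|m_r||m|\le3c|m|^2+O(\sigma\|r\|_2^2/c)\le3c|m|^2+O(\sigma^2\zeta^2+\sigma^4\eta^2).$$
Substituting this in (12) proves the last bound in (8). ∎

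## 6. A nearly associative algebra

We regard a fully symmetric 3-tensor $T$ as a map $\mathbb R^d\to\mathrm{Sym}$, $v\mapsto T_v$, and we write $T_i=T_{e_i}$. Symmetry gives $T^*(v\odot w)=T_vw=T_wv$ and $\sum_iT_i^2=T^*T$. For a symmetric matrix $D$ it also gives
$$\operatorname{Ric}(TDT^*)=\sum_iT_iDT_i=\sum_{i,l}D_{il}T_iT_l,\qquad \Big\|\sum_iT_iDT_i\Big\|\le\|T\|_{\rm op}^2\|D\|.\tag{13}$$
The inequality follows from Cauchy–Schwarz applied to $\sum_i\langle T_iD,D'T_i\rangle$, for $D'\in\mathrm{Sym}$.

Put
$$\nu=\sqrt d/j,\qquad X_0=\{x\in X: c+z(x)\ge0\}.$$
Note that $\nu\ge j^{-1/2}\gtrsim\epsilon$. We do not assume that $\nu$ is small.

**Proposition 8.** We have $\eta\lesssim j^{-1/2}$, $\zeta\lesssim\sigma$ and
$$N\le\binom{d+1}2+O(d/j).$$
Moreover, there are a symmetric 3-tensor $L$ and a number $\alpha\asymp1/c$ with the following properties, where $\gamma=\alpha/d$.

(a) $\|L\|_{\rm op}^2\lesssim1/c$ and $L^*L=\alpha I+O(\nu/c)$.

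(b) $L_vL_w=L_{L_vw}+\gamma(\langle v,w\rangle I-vw^T)+K(v,w)$, where the 4-tensor $K$ satisfies $\|K\|\lesssim\nu/c$.

(c) $\mathbb E\,1_{X_0}|L_xx-x|^2\lesssim\sigma\nu^2$ and $\mathbb E\|K(x,x)\|^2\lesssim\epsilon\nu^2$.

(d) $1/(2\alpha)=\sqrt{j/d}+O(1/\sqrt{jd})$.

*Proof.* Put $u=1+z/c$, $\mu=\mathbb E\,ux=m/c$ and $\theta=\epsilon(1+\eta)/c$.

*Step 1: the fourth moment.* Define $U:L_0^2\to\mathbb R^d$ by $Uf=m_{uf}$. Then $U^*v$ is the function $\langle v,ux-\mu\rangle$. Completing the square in (2) gives
$$\mathcal S^*\mathcal S=\beta+2cU^*U-R,\tag{14}$$
where $R$ is the compression to $L_0^2$ of the operator with kernel $2z(x)z(y)(1+\langle x,y\rangle/c)$. Off the diagonal $\langle x,y\rangle=O(1)$, and $z$ is bounded. Hence
$$\|R\|^2\lesssim c^{-2}(\zeta^4+\beta\zeta^2),\qquad\text{so}\qquad\|R\|\lesssim\sigma^2(1+\eta)/c=c\sigma\theta .$$

Define
$$\Sigma'=UU^*,\qquad \Lambda=2c(\beta+2c\Sigma')^{-1},\qquad T^0=\mathcal SU^*,$$
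$$W=1-U^*\Lambda U=\beta(\beta+2cU^*U)^{-1}.$$
Then $0\preceq W\preceq1$. The two operators
$$\mathcal SW\mathcal S^*=\mathcal C-T^0\Lambda T^{0*}\qquad\text{and}\qquad W^{1/2}\mathcal S^*\mathcal SW^{1/2}=\beta-W^{1/2}RW^{1/2}$$
have the same nonzero eigenvalues. They act on spaces of dimensions $\binom{d+1}2$ and $N-1$. Therefore
$$\|\mathcal C-T^0\Lambda T^{0*}-\beta\|^2=\|W^{1/2}RW^{1/2}\|^2+\Big(\tbinom{d+1}2+1-N\Big)\beta^2.\tag{15}$$
Since $N\ge\binom{d+1}2$, we obtain
$$\mathcal C=\beta+T^0\Lambda T^{0*}+O(c\sigma\theta).\tag{16}$$

*Step 2: $\Lambda$ is nearly scalar.* Apply $\operatorname{Ric}$ to (16). The error becomes
$$O(\sqrt d\,c\sigma\theta)=O\big(\rho\sigma(1+\eta)/\sqrt j\big),$$
and this also bounds $S_z$. It is a small multiple of $\rho\sigma$, because
$$\eta^2/j\lesssim1/(\epsilon j)\asymp\sqrt{d/j}\,/a\le j^{-1/2}+a^{-1}.$$
Since $\beta(d+1)/2\ge\frac34\rho\sigma$ and $\Lambda\succeq0$, (7) yields $\Sigma\succeq\frac12\sigma I$.

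By (3), (8) and (11),
$$\Sigma'=(1+\zeta^2/c^2)\Sigma+S_r/c^2-\mu\mu^T=(1+\zeta^2/c^2)\Sigma+O(\sigma\epsilon(1+\eta)).$$
Here $\epsilon(1+\eta)\lesssim\sqrt\epsilon$ is small. So all eigenvalues of $\Sigma'$ are $\asymp\sigma$. Put
$$\sigma'=(1+\zeta^2/c^2)\sigma,\qquad \kappa=\beta+2c\sigma'\asymp c\sigma,\qquad \lambda=2c/\kappa .$$
Then $\|\Lambda\|_{\rm op}\lesssim1/\sigma$, and
$$\Sigma'=\sigma'I+O(\sigma(\eta+\theta)),\qquad \Lambda=\lambda I+O((\eta+\theta)/\sigma).\tag{17}$$

*Step 3: symmetrization, and the bound on $\eta$.* We have $T^0v=\mathbb E\,u\langle v,x\rangle xx^T-\langle\mu,v\rangle\Sigma$. Hence
$$T_v:=T^0v-2\mu\odot\Sigma v$$
defines a fully symmetric tensor. By (8), $|\mu|\lesssim\sigma\sqrt c\,\theta$. Also $\|\Sigma\|\lesssim1$ and $\sigma\theta\lesssim1$. Therefore
$$\|T-T^0\|\lesssim\sigma\sqrt c\,\theta,\qquad \|T^0\|_{\rm op}+\|T\|_{\rm op}\lesssim\sigma\sqrt c .$$
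In particular, (16) also holds with $T$ in place of $T^0$.

By (14), $\mathcal S^*T^0=U^*(\beta+2c\Sigma')-RU^*$. Multiplying on the left by $U$ gives $T^{0*}T^0$. With (17), these formulas give
$$\mathcal S^*T=\kappa U^*+O\big(c\sigma^{3/2}(\eta+\theta)\big),\qquad T^*T=\kappa\sigma'I+O\big(c\sigma^2(\eta+\theta)\big).\tag{18}$$

By (13), (17) and (18), $\operatorname{Ric}(T\Lambda T^*)$ is within $O(c\sigma(\eta+\theta))$ of a scalar matrix. Also $\Sigma^2=\sigma^2I+O(\sigma^2\eta)$. Apply $\operatorname{Ric}$ to (16) again and take traceless parts. This gives
$$\rho\sigma\eta\lesssim\sigma\eta+\rho\sigma(1+\eta)/\sqrt j .$$
As $\rho$ and $j$ are large, $\eta\lesssim j^{-1/2}$.

It follows that $\zeta\lesssim\sigma$, $\theta\asymp a/j$ and $\eta+\theta\lesssim\nu$. Also $\|R\|\lesssim\beta/c$. Since the left side of (15) is nonnegative, $N\le\binom{d+1}2+O(c^{-2})$. This is the asserted bound on $N$.

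*Step 4: properties (a) and (d).* Set $L=T/\kappa$ and $\alpha=\sigma'/\kappa$. Then (a) follows from Step 3.

We have $\rho^2-(a^2-1)=2c\rho+1-c^2$, and $1-c^2=O(\sigma^2d)$ by (4). Also $\beta/2=(a^2-1)/d^2+O(\sigma^2/d)$. Therefore
$$\sigma^2-\beta/2=\frac{2c\sigma}d\,(1+O(\epsilon)).\tag{19}$$
It follows that
$$\frac1{2\alpha}=c+\frac\beta{2\sigma'}=c+\sigma+O(c/d+\sigma\epsilon^2).$$
By (5), $(c+\sigma)^2=j/d+O(1/d)$. This proves (d).

*Step 5: property (b).* The fourth moment tensor of $X$, viewed as an operator on $\mathrm{Sym}$, is $\mathcal C+\Sigma\otimes\Sigma$. We have $\|\Sigma\otimes\Sigma-\sigma^2I\otimes I\|\lesssim\sigma\eta\lesssim c\sigma\nu$. So (16) and (17) give
$$\mathbb E\,x^{\otimes4}=\sigma^2I\otimes I+\beta+\lambda TT^*+O(c\sigma\nu).$$
The left side takes the same value on the pairs $(v\odot p,\,w\odot p')$ and $(v\odot w,\,p\odot p')$. Comparing the right sides gives
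$$\lambda(T_vT_w-T_{T_vw})=(\sigma^2-\beta/2)(\langle v,w\rangle I-vw^T),$$
up to a 4-tensor of norm $O(c\sigma\nu)$.

Divide by $\lambda\kappa^2=2c\kappa$. By (19), the coefficient on the right becomes $\gamma(1+O(\epsilon))$. Replacing it by $\gamma$ changes the tensor by $O(\gamma\epsilon d)=O(\nu/c)$. This proves (b).

*Step 6: property (c).* The first formula in (18) says that
$$\mathbb E\,\big|L_xx-\mathbb EL_xx-(ux-\mu)\big|^2\lesssim\sigma\nu^2 .$$
We have $|\mu|\lesssim\sqrt\sigma\,\epsilon$ and $T^*I=2Uz-2\Sigma\mu=O(\sigma^{3/2})$. Therefore
$$|\mathbb EL_xx|=|\sigma L^*I+L^*E|\lesssim\sqrt\sigma\,\epsilon+\sigma\eta/\sqrt c\lesssim\sqrt\sigma\,\nu .$$
On $X_0$ we have $u\ge0$, so $|u-1|\le|u^2-1|=|\zeta^2+r|/c^2$. By (11),
$$\mathbb E\,1_{X_0}|(u-1)x|^2\lesssim\sigma d(\epsilon^4+\epsilon^3\eta^2)\lesssim\sigma\nu^2 .$$
These estimates prove the first part of (c).

By (a) and (13), $\mathbb EL_x^2=\gamma\rho I+O(\epsilon\nu)$. Also $\|\gamma\Sigma\|\lesssim\epsilon/\sqrt d\le\epsilon\nu$. Hence
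$$\mathbb EK(x,x)=\mathbb EL_x^2-L_{\mathbb EL_xx}-\gamma(\rho I-\Sigma)=O(\sqrt\epsilon\,\nu).$$
Each entry of $K(x,x)$ is a quadratic form in $x$. The sum of their variances is therefore at most $V\|K\|^2\lesssim\epsilon\nu^2$. This proves the second part of (c). ∎

## 7. Integrality

Define $q_*$ by $1/q_*=1/(2\alpha)+2\sigma$. By Proposition 8(d),
$$\frac1{q_*}=\sqrt{\frac jd}+\frac{2a}d+O\Big(\frac1{\sqrt{jd}}\Big),\qquad q_*\asymp\sqrt{d/j}.\tag{20}$$

**Proposition 9.** $\operatorname{dist}(q_*,\mathbb Z)\lesssim(\nu+\nu^2)/\sqrt j$.

*Proof.* Write $\mathbb E_0$ for the average of an expression multiplied by the indicator that all its variables lie in $X_0$.

*Step 1: approximate projections.* We adjoin a unit to the algebra. Define symmetric matrices of order $d+1$ by
$$A_v=\begin{pmatrix}0&\sqrt\gamma\,v^T\\ \sqrt\gamma\,v&L_v\end{pmatrix}.$$
Property (b) becomes
$$A_vA_w=A_{L_vw}+\gamma\langle v,w\rangle I+\big(0\oplus K(v,w)\big).\tag{21}$$

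By (a), $\|A_v\|^2\lesssim|v|^2/c$, and
$$\operatorname{tr}A_vA_w=\alpha\langle v,w\rangle+\langle Fv,w\rangle\quad\text{for a matrix }F\text{ with }\|F\|\lesssim\nu/c.$$
The positive semidefinite matrix $\sum_iA_{e_i}^2$ has diagonal blocks $\alpha$ and $\gamma I+L^*L$. So its operator norm is $O(1/c)$, and Proposition 6 gives $\|\mathbb EA_x^2\|_{\rm op}\lesssim\epsilon$.

Put $h=\sqrt{1+4\gamma\rho}=1+O(\epsilon)$, so that $q_*=2\alpha/h^2$. Define
$$P_x=h^{-1}\big(A_x+\tfrac{h-1}2I\big).$$
Then $\|\mathbb EP_x^2\|_{\rm op}\lesssim\epsilon$. By (21),
$$h^2(P_x^2-P_x)=A_{L_xx-x}+2\gamma z(x)I+\big(0\oplus K(x,x)\big),$$
$$h^2[P_x,P_y]=0\oplus\big(K(x,y)-K(y,x)\big).$$
The term $2\gamma zI$ has mean squared norm $O(\epsilon^2/d)$. So (b) and (c) give
$$\mathbb E_0\|P_x^2-P_x\|^2\lesssim\epsilon\nu^2,\qquad \mathbb E\|[P_x,P_y]\|^2\lesssim\sigma^2\|K\|^2\lesssim\epsilon^2\nu^2 .$$

*Step 2: rounding.* Let $\hat P_x$ be the spectral projection of $P_x$ for the eigenvalues at least $1/2$. Put $D_x=\hat P_x-P_x$. Then $\|D_x\|\le2\|P_x^2-P_x\|$ and $\hat P_x\preceq4P_x^2$. Hence
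$$\mathbb E_0\|D_x\|^2\lesssim\epsilon\nu^2,\qquad \|\mathbb E\hat P_x\|_{\rm op}\lesssim\epsilon .$$

We have
$$[\hat P_x,\hat P_y]=[P_x,P_y]+[D_x,\hat P_y]+[P_x,D_y].$$
The last two terms have squared norms at most $4\operatorname{tr}(D_x^2\hat P_y)$ and $4\operatorname{tr}(D_y^2P_x^2)$. Therefore
$$\mathbb E_0\|[\hat P_x,\hat P_y]\|^2\lesssim\epsilon^2\nu^2.\tag{22}$$

For orthogonal projections $P$ and $Q$, let $t_i\in[0,1]$ be the eigenvalues of $PQP$. Then
$$\operatorname{dist}(\operatorname{tr}PQ,\mathbb Z)\le2\sum_it_i(1-t_i)=\|[P,Q]\|^2.\tag{23}$$

Expanding the product gives, for some function $f$,
$$\operatorname{tr}\hat P_x\hat P_y=\tfrac12q_*\langle x,y\rangle+f(x)+f(y)+\chi(x,y),\tag{24}$$
where
$$\chi(x,y)=h^{-2}\langle Fx,y\rangle+h^{-1}\operatorname{tr}(D_xA_y+A_xD_y)+\operatorname{tr}D_xD_y .$$
For any fixed matrix $D$, the function $y\mapsto\operatorname{tr}DA_y$ is linear, so $\mathbb E_y(\operatorname{tr}DA_y)^2\lesssim\epsilon\|D\|^2$. It follows that
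$$\mathbb E_0\chi^2\lesssim\epsilon^2(\nu^2+\nu^4).\tag{25}$$

*Step 3: four-cycles.* Put $\pi=a^2/d$, so that $\epsilon^2\asymp\pi/j$ and $\sigma\asymp\pi/a$. Call a quadruple $(x,x',y,y')$ *good* if its points are distinct, lie in $X_0$, and satisfy
$$M_{xy}M_{xy'}M_{x'y}M_{x'y'}=-1 .$$
We claim that at least a proportion $\pi/4$ of all quadruples are good.

Let $\tilde M$ be the kernel $M$ with its diagonal replaced by 1. As an operator on $L^2(X)$ it has Hilbert–Schmidt norm 1. Its operator norm is at most
$$c+\|\Sigma\|_{\rm op}+2\zeta+a/N=c+O(\sigma).$$
By (4), $c^2\le1-\pi+\beta$. So $\operatorname{tr}\tilde M^4\le1-\pi+O(\sigma)$.

This trace is the average of the product of the four signs. So the product is $-1$ for a proportion at least $\pi/3$ of the quadruples. Quadruples with a repeated point have proportion $O(1/N)$. Quadruples with a point outside $X_0$ have proportion at most $4\zeta^2/c^2\lesssim\pi/j$. The claim follows.

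For a good quadruple,
$$\langle x-x',y-y'\rangle=M_{xy}-M_{xy'}-M_{x'y}+M_{x'y'}=\pm2 .$$
Take the corresponding alternating sum of (24). The terms in $f$ cancel, and the main terms sum to $\pm q_*$. By (23),
$$\operatorname{dist}(q_*,\mathbb Z)\le\sum_{v\in\{x,x'\},\ w\in\{y,y'\}}\Big(\|[\hat P_v,\hat P_w]\|^2+|\chi(v,w)|\Big).$$
Average over the good quadruples, using (22), (25) and Cauchy–Schwarz. This gives
$$\operatorname{dist}(q_*,\mathbb Z)\lesssim\frac{\epsilon^2\nu^2}\pi+\frac{\epsilon(\nu+\nu^2)}{\sqrt\pi}\lesssim\frac{\nu+\nu^2}{\sqrt j}.\qquad∎$$

## 8. Proofs of the theorems

*Proof of Theorem 2.* By Proposition 5 we may assume $a\ge a_0$. We know that $j\ge-3$. Let $C_1$ be a large constant. If $j<C_1d^{2/5}$, then $d\le2a^2$, and the first alternative holds.

Otherwise Proposition 9 applies, and its error term $d^{1/2}j^{-3/2}+dj^{-5/2}$ is small. So the integer $q$ nearest to $q_*$ satisfies $q\ge1$ and $q\asymp\sqrt{d/j}$. By (20) and Proposition 9,
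$$\frac1q-\frac{2a}d=\sqrt{\frac jd}+O\Big(\frac{1+\nu}{\sqrt{jd}}\Big).$$
Square this, multiply by $d$, and substitute $j=d-a^2$. We obtain
$$d\,(1-q^{-2})=(a-2/q)^2+O(1+\nu).\tag{26}$$

If $q=1$, then $j\asymp d$ and $\nu\lesssim1$. So (26) bounds $a$ by an absolute constant, which contradicts $a\ge a_0$.

Thus $q\ge2$. Since $\nu\le d^{1/10}$, (26) gives $d\asymp a^2$. It follows that $q\lesssim d^{3/10}\asymp a^{3/5}$ and $\nu\asymp q^2/a$. Dividing (26) by $1-q^{-2}$ gives the second alternative. ∎

*Proof of Theorem 1.* For a given $a$, the number of dimensions allowed by Theorem 2 is
$$O(a^{4/5})+\sum_{q\le Ca^{3/5}}O(1+q^2/a)=O(a^{4/5}).$$
If $d\le D$, then $a\le\sqrt{D+3}$. Summing over $a$ gives $O(D^{9/10})$ dimensions. In every other dimension $d$ with $C\le d\le D$, each two-distance set with at least $\binom{d+1}2$ points is similar to $J_d$. ∎

*Proof of Theorem 3.* We may assume that $d$ is large and, by Proposition 5, that a largest set has $a\ge a_0$. Since $j\ge-3$, we have $\Delta(d)\le j+4$. If $j\ge j_0$, apply Proposition 8. Otherwise $\Delta(d)$ is bounded, and the bound $g(d)\le\binom{d+2}2$ suffices. ∎

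## References

[Ba] I. Balla, Equiangular lines via matrix projection, *Adv. Math.* 482 (2025), 110620.

[BDKS] I. Balla, F. Dräxler, P. Keevash, B. Sudakov, Equiangular lines and spherical codes in Euclidean space, *Invent. Math.* 211 (2018), 179–212.

[BBS] E. Bannai, E. Bannai, D. Stanton, An upper bound for the cardinality of an $s$-distance subset in real Euclidean space, II, *Combinatorica* 3 (1983), 147–152.

[Bl] A. Blokhuis, *Few-distance sets*, CWI Tract 7, Amsterdam, 1984.

[B+] B. Bu, C.-Y. Lee, Y.-H. Sheng, M.-T. Tsai, H. Yi, W.-H. Yu, Johnson optimality and uniqueness for distance ratio $1:\sqrt2$, arXiv:2610.40367.

[CGSS] P. J. Cameron, J.-M. Goethals, J. J. Seidel, E. E. Shult, Line graphs, root systems, and elliptic geometry, *J. Algebra* 43 (1976), 305–327.

[GKM] H.-J. Ge, J. Koolen, A. Munemasa, A 2-distance set with 277 points in the Euclidean space of dimension 23, *Discrete Comput. Geom.* 76 (2026), 1679–1686.

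[GY] A. Glazyrin, W.-H. Yu, Upper bounds for $s$-distance sets and equiangular lines, *Adv. Math.* 330 (2018), 810–833.

[J+] Z. Jiang, J. Tidor, Y. Yao, S. Zhang, Y. Zhao, Spherical two-distance sets and eigenvalues of signed graphs, *Combinatorica* 43 (2023), 203–232.

[KRS] V. Kumar, S. B. Rao, N. M. Singhi, Graphs with eigenvalues at least $-2$, *Linear Algebra Appl.* 46 (1982), 27–42.

[LRS] D. G. Larman, C. A. Rogers, J. J. Seidel, On two-distance sets in Euclidean space, *Bull. London Math. Soc.* 9 (1977), 261–267.

[Li] P. Lisoněk, New maximal two-distance sets, *J. Combin. Theory Ser. A* 77 (1997), 318–338.

[Mu] O. R. Musin, Spherical two-distance sets, *J. Combin. Theory Ser. A* 116 (2009), 988–995.

[Sh] M. Shinohara, Uniqueness of maximum three-distance sets in the three-dimensional Euclidean space, arXiv:1309.2047.

[SÖ] F. Szöllősi, P. R. J. Östergård, Constructions of maximum few-distance sets in Euclidean spaces, *Electron. J. Combin.* 27 (2020); arXiv:1804.06040.

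[Yi] H. Yi, Isosceles sets and two-distance sets in Euclidean space, arXiv:2611.05421.
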